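\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\len}{length}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
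\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{intheorem}{Theorem}

\title{Integral polynomiality of the double ramification cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A\in\Z^n$ be a vector whose sum is divisible by $2g-2+n$. Pixton and Spelier showed that the double ramification cycle $\DR_g(A)$ depends polynomially on $A$ in the rational Chow ring of $\Mbar_{g,n}$. We prove that it is a polynomial of degree at most $2g$ in the Chow ring with integer coefficients, over any field and with no prime inverted. The bound is sharp. The same holds for the class of the Abel--Jacobi section in any fine compactified Jacobian, and for the double ramification cycle of arbitrary degree zero line bundles on a projective family of pointed prestable curves. The proof uses Hilbert schemes of points on nodal curves, and does not use Pixton's formula.
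\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\Mbar_{g,n}$ be the stack of stable curves of genus $g$ with $n\geq1$ markings over a field $\Bbbk$. Let $\Lambda\subset\Z^n$ be the lattice of vectors $A=(a_1,\dots,a_n)$ such that $\sum a_i=k(2g-2+n)$ for some $k\in\Z$. Every $A\in\Lambda$ gives a line bundle
\[
L_A=(\omega_C^{\log})^{-k}\Bigl(\sum a_ip_i\Bigr)
\]
of total degree zero on the universal curve. Over $\Mcal_{g,n}$ it defines a section $\sigma_A$ of the multidegree zero Jacobian $J\to\Mbar_{g,n}$. Pulling back the closure $\overline{\sigma_A}\subset J$ along the zero section $e$ gives the \emph{double ramification cycle}
\[
\DR_g(A)=e^*[\overline{\sigma_A}]\in\CH^g(\Mbar_{g,n}).
\]
This is the class constructed by Holmes \cite{Hol}; see also \cite[Section~3]{BHPSS}, where it is compared with the definitions through rubber maps \cite{GV} and logarithmic geometry \cite{MW}. The construction involves no denominators, and \emph{all Chow groups in this paper have integer coefficients}.

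In characteristic zero, the image of $\DR_g(A)$ in $\CH^g(\Mbar_{g,n})\otimes\Q$ is given by Pixton's formula \cite{JPPZ,BHPSS}. By analysing the graph sums in that formula, Pixton \cite{Pix}, using ideas of Zagier, and Spelier \cite{Spe} proved that this image is polynomial in $A$. Its degree is at most $2g$. The universal version of the formula is polynomial as well, and it computes the rational class of the Abel--Jacobi section in a compactified Jacobian; see Bae, Molcho and Pixton \cite{BMP}. A related rational polynomiality result, for multiplication by $N$ on degenerations of torus rank one, is proved in \cite{BFLM}.

Pixton's formula has denominators, so these results do not see the torsion in the Chow ring of the stack $\Mbar_{g,n}$. They say that the differences of order $2g+1$ of the function $A\mapsto\DR_g(A)$ are torsion classes. We show that these differences are zero.

\begin{intheorem}[Theorem~\ref{thm:main}]
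\label{inthm:main}
Over any field, $A\mapsto\DR_g(A)\in\CH^g(\Mbar_{g,n})$ is polynomial of degree at most $2g$. That is, there are unique integral classes $c_j\in\CH^g(\Mbar_{g,n})$ such that for all $A\in\Lambda$
\[
\DR_g(A)=\sum_{j_1+\dots+j_n\leq2g}\binom{a_1}{j_1}\cdots\binom{a_{n-1}}{j_{n-1}}\binom{k}{j_n}\,c_j .
\]
The same holds for the class $[\overline{\sigma_A}]\in\CH^g(\overline J)$ in any fine compactified universal Jacobian $\overline J$ of degree zero.
\end{intheorem}

The stability of the curves and the particular form of $L_A$ play no role.

\begin{intheorem}[Theorem~\ref{thm:universal}]
\label{inthm:universal}
Let $C\to T$ be a projective family of prestable curves of genus $g$ with a marked point, over any algebraic stack $T$ of finite type over $\Bbbk$. For all line bundles $L_0,\dots,L_{2g+1}$ on $C$ of total degree zero,
\[
\sum_{I\subset\{1,\dots,2g+1\}}(-1)^{|I|}\DR\Bigl(L_0\otimes\bigotimes_{i\in I}L_i\Bigr)=0\qquad\text{in }\CH^g_{\mathrm{op}}(T).
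\]
\end{intheorem}

The bound $2g$ is attained (Remark~\ref{rem:sharp}), and Theorem~\ref{inthm:main} has no analogue in $K$-theory (Remark~\ref{rem:K}). We do not know whether the marked point can be dropped from Theorem~\ref{inthm:universal}.

The proof is geometric. A difference of order $2g+1$ of Abel--Jacobi sections is the image of cycles on the relative Hilbert schemes $C^{[m]}$, with $m>2g$, under certain correspondences $\Psi_m$. We show that in the relevant dimension the Chow group of $C^{[m]}$ is generated by three kinds of cycles: those whose subschemes contain the marked point, those swept out by products of projective lines attached to a disconnecting set of nodes, and those lying over a locus of codimension greater than $g$ in the base. Dimension counts then show that $\Psi_m$ kills each kind.

Several ingredients come from earlier work. For smooth curves $\Psi_m$ is a version of the modified diagonal of Gross and Schoen \cite{GS}, and integral relations between cycles on symmetric powers and on Jacobians were developed by Collino \cite{Col} and by Moonen and Polishchuk \cite{MP}. The products of lines are Ran's node polyscrolls \cite{Ran2}. The special role of disconnecting sets of nodes parallels the support theorem of Migliorini, Shende and Viviani \cite{MSV}.

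Section~\ref{sec:definitions} fixes the definitions. Section~\ref{sec:hilb} gives the generators of the Chow groups of $C^{[m]}$. Section~\ref{sec:differences} proves polynomiality for Abel--Jacobi sections of versal families, and Section~\ref{sec:dr} deduces Theorems~\ref{inthm:main} and~\ref{inthm:universal}.

\section{Definitions}
\label{sec:definitions}

We use the intersection theory of \cite{Ful}, extended to algebraic spaces and quotient stacks as in \cite{EG}.

\begin{definition}
A map $f\colon G\to M$ between abelian groups is \emph{polynomial of degree at most $D$} if
\[
\sum_{I\subset\{1,\dots,D+1\}}(-1)^{|I|}f\Bigl(x_0+\sum_{i\in I}x_i\Bigr)=0\qquad\text{for all }x_0,\dots,x_{D+1}\in G.
\]
\end{definition}

Equivalently, the linear extension of $f$ to the group ring $\Z[G]$ kills the $(D+1)$-st power of the augmentation ideal. Write $\Delta_yf(x)=f(x+y)-f(x)$. For $G=\Z^n$ with standard basis $\epsilon_i$, expanding $[x]=\prod_i(1+([\epsilon_i]-1))^{x_i}$ modulo this power gives Newton's formula
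\begin{equation}
\label{eq:newton}
f(x)=\sum_{j_1+\dots+j_n\leq D}\binom{x_1}{j_1}\cdots\binom{x_n}{j_n}\,(\Delta_{\epsilon_1}^{j_1}\cdots\Delta_{\epsilon_n}^{j_n}f)(0),
\end{equation}
and this is the only expansion of $f$ in these binomial coefficients.

\begin{definition}
A \emph{nodal family} is a flat projective morphism $C\to S$ whose geometric fibres are nodal curves, possibly disconnected. It is \emph{pointed of genus $g$} if these fibres are connected of arithmetic genus $g$ and we are given a section $p$ of the smooth locus. It is \emph{versal} if $S$ is smooth over $\Bbbk$ and the nodes of each geometric fibre have \'etale local equations $xy=t_1,\dots,xy=t_\delta$, where the $t_i$ are functions on the base with linearly independent differentials.
\end{definition}

The universal curve over $\Mbar_{g,n}$ is versal, and versality is preserved by smooth base change. We write $S^\circ\subset S$ for the locus of smooth fibres. For a point $s$ we write $\dim(s)$ for the dimension of its closure. Thus any $W$ of finite type over $S$ has dimension $\max_s(\dim(s)+\dim W_s)$.

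Suppose that $C\to S$ is pointed and versal, with $S$ a scheme of dimension $d$. Let $\delta(s)$ and $v(s)$ be the numbers of nodes and of irreducible components of the geometric fibre at $s$. The first Betti number of its dual graph is $h(s)=\delta(s)-v(s)+1$. Versality gives
\begin{equation}
\label{eq:versal}
\dim(s)\leq d-\delta(s),\qquad\text{that is,}\qquad \dim(s)+h(s)\leq d+1-v(s).
\end{equation}

Let $\Jcal\to S$ be the algebraic space of simple torsion-free sheaves of rank one and degree zero on the fibres \cite{AK,Est}. It is locally of finite type, and in general not separated. It contains as open subspaces the multidegree zero Jacobian $J$ and all fine compactified Jacobians of degree zero. Let $\Pic_0(C)$ be the group of line bundles on $C$ of total degree zero on the fibres. This group acts on $\Jcal$ by tensor product.

\begin{definition}
\label{def:AJ}
Let $X\subset\Jcal$ be an open subspace of finite type containing $J|_{S^\circ}$. For $L\in\Pic_0(C)$, let
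\[
\AJ_X(L)\in\CH_d(X)
\]
be the class of the closure in $X$ of the section $\sigma_L\colon S^\circ\to J$ defined by $L$. We put $\DR(L)=e^*\AJ_J(L)\in\CH^g(S)$.
\end{definition}

These classes commute with smooth base change, and the definition also makes sense over a smooth quotient stack. Over $\Mbar_{g,n}$ we have $\DR(L_A)=\DR_g(A)$.

For a nodal family, $C^{[m]}=\Hilb^m(C/S)$ denotes the relative Hilbert scheme of $m$ points. It is projective over $S$. The following facts are well known; see \cite{Ran1}. We recall why they hold in every characteristic.

\begin{lemma}
\label{lem:hilb}
\begin{enumerate}
\item For a field $K$, the proper ideals of finite colength in $K[[x,y]]/(xy)$ are $(x^a,y^b)$ and $(x^a+\lambda y^b)$, with $a,b\geq1$ and $\lambda\in K^\times$. Their colengths are $a+b-1$ and $a+b$.
\item The fibres of $C^{[m]}\to S$ have dimension at most $m$. In each fibre, the subschemes containing a node form a locus of dimension at most $m-1$.
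\item If $C\to S$ is versal and $S$ has pure dimension $d$, then $C^{[m]}$ is smooth over $\Bbbk$ of pure dimension $d+m$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a proper ideal induces $(x^a)$ and $(y^b)$ on the two branches, then it contains $x^{a+1}$ and $y^{b+1}$. It is therefore given by a subspace of $Kx^a\oplus Ky^b$ that surjects onto both summands, which proves (1). So the subschemes of length $l\geq 1$ supported at a node form a family of dimension at most $l-1$, and (2) follows.

For (3), versality reduces us \'etale locally to the family $xy=t$ over $\A^1$. Its Hilbert scheme of $l$ points is the zero locus in the smooth scheme $\Hilb^l(\A^2)\times\A^1$ of the section $xy-t$ of the tautological bundle of rank $l$. At a zero $(Z,t)$, the derivatives of this section along the vector fields $f\partial_x$, $f\partial_y$ and $\partial_t$ are, up to sign, $fy$, $fx$ and $1$. As $f$ varies these span $\Ocal_Z$, so the section is transverse to zero.
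\end{proof}

Let $C\to S$ be a nodal family and $r\geq1$. Let $S_r$ be the Hilbert scheme of $r$ points of the relative singular locus. It is finite and unramified over $S$, and parametrises sets $E$ of $r$ nodes of a fibre. Separating the two branches at each node of $E$ gives a nodal family $C_r\to S_r$ and a finite map $\nu\colon C_r\to C\times_SS_r$. The preimage $\widetilde E\subset C_r$ of $E$ is an \'etale double cover of $E$, and $\nu_*\Ocal(-\widetilde E)$ is the ideal of $E$.

\begin{definition}
\label{def:scroll}
Fix $m$. Put $B_r=\Hilb^{m-2r}(C_r/S_r)$, with universal ideal $I'$. This ideal is invertible near $\widetilde E$, so
\[
\nu_*I'(-\widetilde E)\big/\nu_*I'(-2\widetilde E)
\]
is a vector bundle of rank two on $E\times_{S_r}B_r$. The \emph{scroll} $Q_r$ is the $B_r$-scheme parametrising its line subbundles, that is, the Weil restriction of its projectivisation. The preimage of such a subbundle in $\nu_*I'(-\widetilde E)\subset\Ocal_C$ is an ideal whose quotient is flat of length $r+(m-2r)+r=m$. We obtain projective morphisms
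\[
B_r\xleftarrow{\ q\ }Q_r\xrightarrow{\ j\ }C^{[m]},
\]
where $q$ is \'etale locally a product with $(\P^1)^r$.
\end{definition}

The construction commutes with base change. Concretely, let $(E,Z')$ be a geometric point of $B_r$, and suppose that $Z'$ has multiplicities $a-1$ and $b-1$ at the two points above a node in $E$. Then the subschemes in $j(q^{-1}(E,Z'))$ agree with $Z'$ away from $E$, and at this node they have the ideals
\begin{equation}
\label{eq:scrollideal}
(\alpha x^a+\beta y^b,\ x^{a+1},\ y^{b+1}),\qquad[\alpha:\beta]\in\P^1 .
\end{equation}

If $C\to S$ is versal and $\dim S=d$, then $S_r$ is \'etale locally a disjoint union of loci $t_{i_1}=\dots=t_{i_r}=0$, and $C_r\to S_r$ is again versal. By Lemma~\ref{lem:hilb}, $B_r$ and $Q_r$ are then smooth, and
\begin{equation}
\label{eq:dimQ}
\dim Q_r=(d-r)+(m-2r)+r=d+m-2r .
\end{equation}

\begin{definition}
\label{def:negligible}
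Let $C\to S$ be pointed. Let $\iota\colon C^{[m-1]}\to C^{[m]}$ be the map $Z\mapsto Z+p$, a closed immersion onto the locus of subschemes containing $p$. Let $B_r^{\mathrm{sep}}\subset B_r$ be the open and closed locus where removing $E$ disconnects the geometric fibre. A class on $C^{[m]}$ is \emph{negligible} if it is a sum of classes of the forms
\[
\iota_*\gamma\quad\bigl(\gamma\in\CH_*(C^{[m-1]})\bigr),\qquad\qquad j_*q^*\gamma\quad\bigl(\gamma\in\CH_*(B_r^{\mathrm{sep}}),\ r\geq1\bigr).
\]
\end{definition}

\section{Cycles on Hilbert schemes of nodal curves}
\label{sec:hilb}

This section is devoted to the following statement.

\begin{theorem}
\label{thm:generation}
Let $C\to S$ be a pointed nodal family of genus $g$ over a scheme of finite type over $\Bbbk$. Then $\CH_i(C^{[m]})$ is generated by negligible classes and by classes of subvarieties whose image in $S$ has dimension at most $i-m+g$.
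\end{theorem}

We argue one fibre at a time. The residue fields are arbitrary, and we may not extend them, since this would introduce multiples. Section~\ref{subsec:affine} deals with affine curves and Section~\ref{subsec:projective} with projective curves. The passage from fibres to total spaces rests on a standard lemma.

\begin{lemma}
\label{lem:fibrewise}
Let $f\colon T\to U$ be a morphism of algebraic spaces of finite type over a field, and let $N\subset\CH_i(T)$ be a subgroup. Suppose that for every point $u\in U$, the group $\CH_{i-\dim(u)}(T_u)$ is generated by restrictions of $i$-cycles on $f^{-1}(\overline{\{u\}})$ whose classes lie in $N$. Then $N=\CH_i(T)$.
\end{lemma}
\begin{proof}
Let $V\subset T$ be integral of dimension $i$, with generic point over $u$. The group $\CH_{i-\dim(u)}(T_u)$ is the colimit of the groups $\CH_i(f^{-1}(U'))$ over the dense open subspaces $U'\subset\overline{\{u\}}$. By the localisation sequence, $[V]$ is congruent modulo $N$ to a cycle over a proper closed subset of $\overline{\{u\}}$. We conclude by induction on $\dim(u)$.
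\end{proof}

\subsection{Affine case}
\label{subsec:affine}

\begin{proposition}
\label{prop:affine}
Let $Y$ be a projective nodal curve over a field $K$, possibly disconnected. Let $P$ be a divisor in its smooth locus, \'etale over $K$, that meets every geometric irreducible component. Then
\[
\CH_c(\Hilb^m(Y\setminus P))=0\qquad\text{for }c<m+\chi(\Ocal_Y(-P)).
\]
\end{proposition}
\begin{proof}
Consider the stack of pairs $(F,\tau)$, where $F$ is a torsion-free sheaf of rank one on $Y$ with $\chi(F)=\chi(\Ocal_Y)-m$, and $\tau\colon F|_P\to\Ocal_P$ is an isomorphism. It is a torsor under a torus over an open substack of the stack of coherent sheaves, so it is algebraic. An endomorphism of $F$ is a scalar on each geometric component, so $\Hom(F,F(-P))=0$. Hence the pairs have trivial automorphism group schemes, and the stack is an algebraic space.

Sending a subscheme to its ideal, with the obvious $\tau$, maps $\Hilb^m(Y\setminus P)$ to an open subspace of finite type of this space. We compute the fibre over a field-valued point $(F,\tau)$. A homomorphism $F\to\Ocal_Y$ restricting to $\tau$ is injective, because $P$ meets every component. Its image is then the ideal of a subscheme of length $m$ disjoint from $P$. The same holds in families, as a fibrewise injective map between flat sheaves has flat cokernel. So a nonempty fibre is an affine space under $\Hom(F,\Ocal_Y(-P))$. By Serre duality its dimension is
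\[
h^1(F\otimes\omega_Y(P))\geq-\chi(F\otimes\omega_Y(P))=m+\chi(\Ocal_Y(-P))>c .
\]
An affine space has no nonzero Chow groups below its dimension, so Lemma~\ref{lem:fibrewise} applies with $N=0$.
\end{proof}

\subsection{Projective case}
\label{subsec:projective}

Let $(C,p)$ be a pointed nodal curve of genus $g$ over a field $K$. We first allow all scrolls, and then remove those that do not disconnect the curve.

\begin{proposition}
\label{prop:allscrolls}
For $c<m-g$, the group $\CH_c(C^{[m]})$ is generated by the image of $\iota_*$ and by the subgroups $j_*q^*\CH_{c-r}(B_r)$ for $r\geq1$.
\end{proposition}
\begin{proof}
For $i=0,\dots,\rho$, let $Y_i\subset C$ be the union of the geometric components at distance $i$ in the dual graph from the component containing $p$; here $\rho$ is the largest distance that occurs. These subcurves are Galois invariant, so they are defined over $K$. Put $P_0=p$ and $P_i=Y_i\cap Y_{i-1}$ for $i\geq1$, and set
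\[
Y=\bigsqcup_iY_i,\qquad P=\bigsqcup_iP_i\subset Y,\qquad C_{\leq i}=Y_0\cup\dots\cup Y_i\subset C,
\]
where $P_i$ is viewed as a divisor on $Y_i$. We call the nodes in $P_1,\dots,P_\rho$ \emph{crossing}. At a node in $P_i$ we call the branch in $Y_{i-1}$ \emph{inner}, and we choose coordinates in which it is $y=0$. If there are $\kappa$ crossing nodes, then
\begin{equation}
\label{eq:chi}
\chi(\Ocal_Y(-P))=(1-g+\kappa)-(1+\kappa)=-g .
\end{equation}
Moreover $P$ meets every geometric component of $Y$.

For a geometric point $Z$ of $C^{[m]}$ define
\[
\phi_1(Z)=\sum_{i=0}^\rho\len(Z\cap C_{\leq i}),\qquad
\phi_2(Z)=\sum_{i=0}^\rho\ \sum_{x\in C_{\leq i}}\len_x(Z).
\]
The function $\phi_1$ is a sum of fibre dimensions of coherent sheaves, so it is upper semicontinuous. So is $\phi_2$, which is obtained from $\phi_1$ by replacing each $C_{\leq i}$ by its $m$-th infinitesimal neighbourhood. Put $\phi=\phi_1+\phi_2$. This is a bounded function.

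Let $V\subset C^{[m]}$ be a subvariety of dimension $c$, and let $Z\subset C_{K(V)}$ be its generic point. If $p\in Z$, then $[V]$ lies in the image of $\iota_*$, so assume $p\notin Z$. By descending induction on $\phi(Z)$, it is enough to show that, modulo the proposed generators, $[V]$ is equivalent to a cycle supported on the closed set $\{\phi>\phi(Z)\}$. Over a separable closure of $K(V)$, let $E$ be the set of crossing nodes at which $Z$ is nonempty and is not scheme-theoretically contained in the inner branch. This set is Galois invariant.

\medskip\noindent
\emph{Case 1: $r=|E|\geq1$.} Let $B\subset B_r$ be the open and closed part where all chosen nodes are crossing. Let $Q'\subset q^{-1}(B)$ be the open subset where $\alpha\neq0$ in \eqref{eq:scrollideal} at every chosen node. The ratios $\beta/\alpha$ make $Q'$ a vector bundle of rank $r$ over $B$.

By Lemma~\ref{lem:hilb}(1), the ideal of $Z$ at a node of $E$ can be written uniquely as $(x^a+\lambda y^b,y^{b+1})$ with $a,b\geq1$, where $\lambda=0$ is allowed. Hence $Z$ has a unique lift to $Q'$ with set of nodes $E$. By uniqueness the lift is defined over $K(V)$, so its closure $\widetilde V\subset Q_r$ satisfies $j_*[\widetilde V]=[V]$. Put $W=q(\widetilde V)$ and $\partial=q^{-1}(W)\setminus Q'$. Homotopy invariance for $Q'|_W\to W$ and the localisation sequence give
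\[
[\widetilde V]=q^*\gamma+\eta
\]
with $\gamma\in\CH_{c-r}(W)$ and $\eta$ supported on $\partial$.

The function $\phi_2\circ j$ is constant on the fibres of $q$. The subscheme \eqref{eq:scrollideal} meets the inner branch in length $a$ if $\alpha\neq0$, and in length $a+1$ if $\alpha=0$. So on the fibre of $\partial$ over the generic point of $W$ we have $\phi\circ j>\phi(Z)$. This fibre is dense in $\partial$, because $\partial\to W$ is \'etale locally a product. By semicontinuity $j_*\eta$ is supported on $\{\phi>\phi(Z)\}$, as required.

\medskip\noindent
\emph{Case 2: $E$ is empty.} Then $Z$ is a disjoint union of subschemes $Z_i\subset Y_i\setminus P_i$ defined over $K(V)$, say of lengths $m_i$. Let
\[
T=\prod_i\Hilb^{m_i}(Y_i\setminus P_i),
\]
an open and closed subscheme of $\Hilb^m(Y\setminus P)$. By Proposition~\ref{prop:affine} and \eqref{eq:chi} we have $\CH_c(T)=0$.

The map $Y\setminus P\to C$ is a monomorphism, so it induces a morphism $T\to C^{[m]}$. On the image, both $\phi_1$ and $\phi_2$ are constant with value $\sum_i(m_0+\dots+m_i)$. Let $\overline T\subset Y^{[m]}\times C^{[m]}$ be the closure of the graph. It is proper and contains $T$ as an open subscheme. The point $Z$ lifts to $T$ over $K(V)$. Since $\CH_c(T)=0$, the class $[V]$ is the pushforward of a cycle on $\overline T\setminus T$.

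Let $(Z',Z'')$ be a geometric point of $\overline T\setminus T$. Then $Z'$ meets $P$. By specialisation, $Z'$ has length $m_i$ on $Y_i$, and the zero-cycle of $Z''$ is the image of that of $Z'$. If $Z'$ meets $P_0$, then $Z''$ lies in the image of $\iota$. If $Z'$ meets $P_i$ for some $i\geq1$, then $\phi_2(Z'')>\phi_2(Z)$, because $P_i$ maps into $C_{\leq i-1}$. Semicontinuity gives $\phi_1(Z'')\geq\phi_1(Z)$, so $\phi(Z'')>\phi(Z)$.
\end{proof}

\begin{proposition}
\label{prop:field}
For $c<m-g$, every class in $\CH_c(C^{[m]})$ is negligible.
\end{proposition}
\begin{proof}
We use induction on $g$, for all fields at once. The scheme $S_r$ is finite \'etale over $K$. Take one of its points, that is, a set $E$ of $r$ nodes defined over a finite separable extension of $K$, and let $C_E$ be the corresponding partial normalisation. By Proposition~\ref{prop:allscrolls} it is enough to show that $j_*q^*\gamma$ is negligible for $\gamma\in\CH_{c-r}(C_E^{[m-2r]})$.

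If $C_E$ is geometrically disconnected, which is always so when $g=0$, this holds by definition. Otherwise $(C_E,p)$ is pointed of genus $g-r$, and
\[
c-r<(m-2r)-(g-r).
\]
So $\gamma$ is negligible by induction, and we may assume that it has one of the two forms in Definition~\ref{def:negligible}.

If $\gamma$ is supported on subschemes containing $p$, then so is $j_*q^*\gamma$. Suppose instead that $\gamma=j'_*q'^*\gamma'$ comes from the scroll of a set $E'$ of $r'$ nodes that disconnects $C_E$, defined over a further finite separable extension. The constructions of Definition~\ref{def:scroll} at distinct nodes are independent of each other. Hence the fibre product of the scrolls of $E$ and $E'$ over $C_E^{[m-2r]}$ is the scroll of $E\cup E'$, base changed to this extension. Flat pullback commutes with proper pushforward, so $j_*q^*\gamma$ is obtained through $Q_{r+r'}$ from the pushforward of $\gamma'$ to $B_{r+r'}^{\mathrm{sep}}$. It is therefore negligible.
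\end{proof}

\subsection{Proof of Theorem~\ref{thm:generation}}

\begin{proof}
Apply Lemma~\ref{lem:fibrewise} to $C^{[m]}\to S$, with $N$ the subgroup described in the theorem. Let $s\in S$. If $\dim(s)\leq i-m+g$, every $i$-cycle over $\overline{\{s\}}$ has its class in $N$. Otherwise $i-\dim(s)<m-g$, and every class in $\CH_{i-\dim(s)}(C_s^{[m]})$ is negligible by Proposition~\ref{prop:field}. The maps $\iota$, $j$ and $q$ commute with base change. So by taking closures in $C^{[m-1]}$ and in the $B_r^{\mathrm{sep}}$, we extend such a class to a negligible cycle over $\overline{\{s\}}$.
\end{proof}

\section{Differences of Abel--Jacobi sections}
\label{sec:differences}

Throughout this section $C\to S$ is a pointed versal family of genus $g$, the base $S$ is a connected quasi-projective scheme of dimension $d$, and $X\subset\Jcal$ is as in Definition~\ref{def:AJ}. Our goal is the following.

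\begin{theorem}
\label{thm:AJ}
The map $\AJ_X\colon\Pic_0(C)\to\CH_d(X)$ is polynomial of degree at most $2g$.
\end{theorem}

We first define the correspondences $\Psi_m$. In Section~\ref{subsec:limits} we bound their fibres over singular curves, and in Section~\ref{subsec:vanishing} we show that they kill all $d$-cycles when $m>2g$. In Section~\ref{subsec:proof} we write the differences of $\AJ_X$ in terms of them.

\begin{definition}
Over $S^\circ$, consider for $0\leq i\leq m$ the finite morphism
\[
f_i\colon C^{[i]}\times_SC^{[m-i]}\to C^{[m]}\times_SJ,\qquad(Z_1,Z_2)\mapsto\bigl(Z_1+Z_2,\ \Ocal(Z_1-ip)\bigr).
\]
Let $\Psi_m$ be the closure in $C^{[m]}\times_SX$ of the cycle $\sum_i(-1)^{m-i}f_{i*}[C^{[i]}\times_SC^{[m-i]}]$. It is a cycle of dimension $d+m$, and we write $|\Psi_m|$ for its support.
\end{definition}

For a point $x$ of a smooth fibre, write $u_x=[\Ocal(x-p)]$ in the group ring of the Jacobian. Addition of divisors is \'etale above the \'etale divisors. So over a separably closed field, the fibre of $\Psi_m$ above an \'etale divisor $Z$ on a smooth fibre is the zero-cycle
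\begin{equation}
\label{eq:psi}
\sum_{Z_1\subset Z}(-1)^{|Z|-|Z_1|}\prod_{x\in Z_1}u_x=\prod_{x\in Z}(u_x-1).
\end{equation}

As $C^{[m]}$ is smooth, a cycle $\gamma$ on a scheme $T$ over $C^{[m]}$ has a refined product $\gamma\cdot\Psi_m$, of the same dimension as $\gamma$, on $T\times_{C^{[m]}}|\Psi_m|$ \cite[Section~8.1]{Ful}. As $C^{[m]}$ is proper over $S$, we get homomorphisms
\[
\Psi_{m*}\colon\CH_i(C^{[m]})\to\CH_i(X),\qquad\gamma\mapsto\mathrm{pr}_{X*}(\gamma\cdot\Psi_m).
\]
This does not require $X$ to be proper or separated.

\subsection{Limits over singular curves}
\label{subsec:limits}

Let $s$ be a geometric point of $S$, and let $\Sigma\subset C_s$ be a finite set. Let $X_{s,\Sigma}\subset X_s$ be the set of sheaves $F$ such that $(Z,F)\in|\Psi_m|$ for some $Z$ supported in $\Sigma$. It is closed, because $C_s^{[m]}$ is proper.

\begin{lemma}
\label{lem:limits}
We have $\dim X_s\leq g$ and $\dim X_{s,\Sigma}\leq h(s)$. If $C_s$ is irreducible and $\Sigma$ contains no node, then $X_{s,\Sigma}$ is finite.
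\end{lemma}
\begin{proof}
We may assume that the algebraically closed field of $s$ is uncountable. Let $\widetilde C_s$ be the normalisation of $C_s$. For $F\in X_s$, let $\widetilde F\in\Pic(\widetilde C_s)$ be the pullback of $F$ modulo torsion. The sheaf $F$ is the pushforward of a line bundle from the partial normalisation at the set $E(F)$ of nodes where $F$ is not locally free. It follows that $X_s$ is covered by countably many orbits of $J_s$, so $\dim X_s\leq g$. It also follows that the sheaves with given $E(F)$ and $\widetilde F$ form a single orbit of the torus $\ker(J_s\to\Pic(\widetilde C_s))$, which has dimension $h(s)$.

Let $(Z,F)\in|\Psi_m|$ lie over $s$, with $Z$ supported in $\Sigma$. After a field extension, it is the special point of a morphism from the spectrum of a discrete valuation ring $R$ whose generic point has the form
\[
\bigl(x_1+\dots+x_m,\ \Ocal(x_1+\dots+x_i-ip)\bigr)
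\]
on a smooth curve. The $x_l$ extend to sections of $C_R$, and these specialise into $\Sigma$. Let $\mathcal F$ be the corresponding flat family of sheaves on $C_R$, and put $G=x_1+\dots+x_i-ip$. The smooth locus $U$ of $C_R$ over $R$ is regular, and $\mathcal F|_U$ is invertible. Hence
\[
\mathcal F|_U\cong\Ocal_U(G+G')
\]
for a divisor $G'$ supported on the special fibre. The components of the special fibre of $U$ are pairwise disjoint, and their sum is a principal divisor. So $\Ocal_U(G')$ is trivial on that fibre.

Therefore $F$ is trivial away from $\Sigma$, $p$ and the nodes. This means that $\widetilde F$ lies in the countable subgroup of $\Pic(\widetilde C_s)$ generated by the points above this finite set. So $X_{s,\Sigma}$ is covered by countably many torus orbits, and $\dim X_{s,\Sigma}\leq h(s)$.

Finally, suppose that $C_s$ is irreducible and $\Sigma$ contains no node. Then $G'$ is principal and $G$ is a Cartier divisor on $C_R$. The sheaves $\mathcal F$ and $\Ocal(G)$ have depth two at the nodes, so the isomorphism between them on $U$ extends to $C_R$. Thus $F\cong\Ocal(G_s)$, which leaves finitely many possibilities.
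\end{proof}

\subsection{Vanishing of the correspondence}
\label{subsec:vanishing}

\begin{proposition}
\label{prop:vanishing}
The map $\Psi_{m*}$ kills all negligible classes. If $m>2g$, it is zero on $\CH_d(C^{[m]})$.
\end{proposition}
\begin{proof}
Let $B\xleftarrow{q}Q\xrightarrow{j}C^{[m]}$ be morphisms of projective $S$-schemes, with $B$ smooth over $\Bbbk$ and $q$ smooth. Associativity and the projection formula for refined products \cite[Proposition~8.1.1]{Ful} give
\[
\Psi_{m*}(j_*q^*\gamma)=\mathrm{pr}_{X*}(\gamma\cdot\Theta),\qquad\text{where }\Theta=(q\times\mathrm{id})_*([Q]\cdot\Psi_m).
\]
The class $\Theta$ lies in $\CH_{\dim Q}(W)$, where $W\subset B\times_SX$ is the image of $Q\times_{C^{[m]}}|\Psi_m|$. We show that $\Theta=0$ in the two situations of Definition~\ref{def:negligible}.

\medskip\noindent
\emph{Disconnecting scrolls.} Take $B=B_r^{\mathrm{sep}}$ and $Q=q^{-1}(B)$. The fibre of $W$ over a geometric point $(E,Z')$ of $B_s$ is contained in $X_{s,\Sigma}$, with $\Sigma=E\cup\nu(Z')$. By Lemmas~\ref{lem:hilb}(2) and~\ref{lem:limits}, we get $\dim W_s\leq m-2r+h(s)$. If $B_s$ is nonempty, then $v(s)\geq2$. So \eqref{eq:versal} and \eqref{eq:dimQ} give
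\[
\dim W\leq d+m-2r-1<\dim Q,
\]
and $\Theta=0$.

\medskip\noindent
\emph{Subschemes containing $p$.} Take $B=Q=C^{[m-1]}$ and $j=\iota$, so that $\dim Q=d+m-1$. Let $s\notin S^\circ$. If $v(s)\geq2$, we use the bound $\dim W_s\leq m-1+h(s)$. If $v(s)=1$, then $h(s)\geq1$. Treating separately the subschemes that contain no node and those that contain one, Lemmas~\ref{lem:hilb}(2) and~\ref{lem:limits} give
\[
\dim W_s\leq\max\bigl(m-1,\ m-2+h(s)\bigr)=m-2+h(s).
\]
In both cases \eqref{eq:versal} yields $\dim(s)+\dim W_s\leq d+m-2$. Over $S^\circ$, the space $W$ is finite over the irreducible scheme $Q|_{S^\circ}$. Hence $\dim W\leq\dim Q$, and $\Theta$ is a cycle determined by its fibre over the generic point $Z$ of $Q|_{S^\circ}$. The divisor $Z+p$ is \'etale and $u_p=1$, so this fibre is zero by \eqref{eq:psi}.

\medskip
Now let $m>2g$. By Theorem~\ref{thm:generation}, it remains to consider a subvariety $V\subset C^{[m]}$ of dimension $d$ whose image $S'\subset S$ has dimension at most $d-m+g$. The class $\Psi_{m*}[V]$ is supported on $X|_{S'}$. By Lemma~\ref{lem:limits} this has dimension at most $d-m+2g<d$, so the class is zero.
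\end{proof}

\subsection{Proof of Theorem~\ref{thm:AJ}}
\label{subsec:proof}

\begin{proof}
Put $N=2g+1$, and let $L_0,\dots,L_N\in\Pic_0(C)$. Let $K$ be the function field of $S$. We must show that the closure in $X$ of the zero-cycle
\[
\zeta=[L_0]\prod_{i=1}^N([L_i]-1)\in\Z[J(K)]
\]
is rationally equivalent to zero.

\medskip\noindent
\emph{Step 1: representing the line bundles by divisors.} Choose a relatively ample line bundle $\Hcal$ on $C$, of degree $b$, which is so positive that on every fibre $\Hcal$ and the $\Hcal\otimes L_i$ are very ample, have no $H^1$, and separate any $g+1$ points. Let $\mathbb V\to S$ be the vector bundle parametrising, for each $i=1,\dots,N$, a section of $\Hcal\otimes L_i$ and a section of $\Hcal$ on a fibre. Let $S'\subset\mathbb V$ be the open set where none of these $2N$ sections vanishes on a whole geometric component. Its complement has codimension greater than $g$, and the fibres of $X\to S$ have dimension at most $g$. So pullback gives an isomorphism
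\[
\CH_d(X)\cong\CH_{\dim S'}(X\times_SS').
\]
We may therefore replace $S$ by $S'$, and we keep the notation $S$, $d$, $K$. The sections now define relative effective Cartier divisors $D_i$ and $D_i'$, finite over $S$, with $\Ocal(D_i)\cong\Hcal\otimes L_i$ and $\Ocal(D_i')\cong\Hcal$. Their sum $D=\sum_i(D_i+D_i')$ has two properties.
\begin{enumerate}
\item[(a)] $D_K$ is \'etale over $K$. This is Bertini's theorem.
\item[(b)] If $\dim(s)=d-\delta(s)$, then $D_s$ contains no node. Indeed, by \eqref{eq:versal} for the original base, such a point $s$ is the generic point of a fibre of $\mathbb V$, and a generic section does not vanish at a given node.
\end{enumerate}

Tensoring with an element of $\Pic_0(C)$ maps $X$ isomorphically onto another open subspace as in Definition~\ref{def:AJ}, and multiplies $\zeta$ by that element. Since $X$ is arbitrary, we may assume that $L_0=\Hcal(-bp)^{\otimes N}$.

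\medskip\noindent
\emph{Step 2: the generic fibre.} Over a separable closure of $K$ we now have
\[
\zeta=\prod_{i=1}^N\Bigl(\prod_{x\in D_i}u_x-\prod_{x\in D_i'}u_x\Bigr).
\]
Substitute $u_x=1+(u_x-1)$ and expand. In each factor the constant terms cancel, so
\begin{equation}
\label{eq:expansion}
\zeta=\sum_Z\varepsilon(Z)\prod_{x\in Z}(u_x-1).
\end{equation}
Here $Z=Z_1\sqcup\dots\sqcup Z_N$, where each $Z_i$ is a nonempty subset either of $D_i$ or of $D_i'$, and the sign $\varepsilon(Z)$ has a factor $-1$ for each $Z_i$ of the second kind. In particular $|Z|\geq N$.

The sum $z_m=\sum_{|Z|=m}\varepsilon(Z)[Z]$ is Galois invariant, so it is a zero-cycle on $C_K^{[m]}$. Let $\overline z_m$ be its closure, a $d$-cycle on $C^{[m]}$. By (a), \eqref{eq:psi} and \eqref{eq:expansion}, we have an equality of zero-cycles on $J_K$
\begin{equation}
\label{eq:generic}
\zeta=\sum_{m>2g}\Psi_{m*}(z_m).
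\end{equation}

\medskip\noindent
\emph{Step 3: there are no boundary terms.} The class $\Psi_{m*}(\overline z_m)$ comes from $\CH_d(W)$, where $W\subset X$ is the image of $|\overline z_m|\times_{C^{[m]}}|\Psi_m|$. All subschemes in $|\overline z_m|$ are supported in $D$, so each geometric fibre $W_s$ is contained in $X_{s,D_s}$. We claim that
\[
\dim(s)+\dim W_s<d
\]
for every $s\in S$ other than the generic point.

By Lemma~\ref{lem:limits} we have $\dim W_s\leq h(s)$. So the claim follows from \eqref{eq:versal} unless $v(s)=1$ and $\dim(s)=d-\delta(s)$. In that case $W_s$ is finite, by (b) and Lemma~\ref{lem:limits}, and the claim holds because $\dim(s)<d$.

The generic fibre of $W$ is finite. Hence $\dim W\leq d$, and all components of $W$ of dimension $d$ dominate $S$. It follows that $\Psi_{m*}(\overline z_m)$ is the class of the closure of the zero-cycle $\Psi_{m*}(z_m)$. By \eqref{eq:generic}, the closure of $\zeta$ has class $\sum_{m>2g}\Psi_{m*}(\overline z_m)$, and this is zero by Proposition~\ref{prop:vanishing}.
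\end{proof}

The theorem extends to the stacks that we need.

\begin{corollary}
\label{cor:stack}
Let $\Bcal=[U/G]$, where $G$ is a product of general linear groups and $U$ is a smooth quasi-projective scheme with a $G$-linearised ample line bundle. Then Theorem~\ref{thm:AJ} holds for pointed versal families of genus $g$ over $\Bcal$. In particular, $\DR\colon\Pic_0(C)\to\CH^g(\Bcal)$ is polynomial of degree at most $2g$.
\end{corollary}
\begin{proof}
Choose a representation of $G$ with an open subset $V$, whose complement has codimension greater than $g$, such that $V$ is a $G$-torsor over a product of Grassmannians. Then $S=(U\times V)/G$ is a quasi-projective scheme, smooth over $\Bcal$. By the definition of equivariant Chow groups \cite{EG}, pullback identifies $\CH_{\dim\Bcal}(X)$ with $\CH_{\dim S}(X\times_\Bcal S)$, and it respects the classes $\AJ_X(L)$. Apply Theorem~\ref{thm:AJ} to each component of $S$. For the last statement, take $X=J$ and apply the homomorphism $e^*$.
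\end{proof}

\section{Integral polynomiality of the double ramification cycle}
\label{sec:dr}

We now apply Corollary~\ref{cor:stack}, first to the stack of stable curves.

\begin{theorem}
\label{thm:main}
Let $\Bbbk$ be any field, $n\geq1$ and $2g-2+n>0$. Let $\overline J\to\Mbar_{g,n}$ be a fine compactified universal Jacobian of degree zero, for instance one of those of \cite{KP}. Then the maps
\[
A\mapsto\DR_g(A)\in\CH^g(\Mbar_{g,n})\qquad\text{and}\qquad A\mapsto[\overline{\sigma_A}]\in\CH^g(\overline J)
\]
on $\Lambda$ are polynomial of degree at most $2g$.
\end{theorem}
\begin{proof}
Embedding the curves by $(\omega^{\log})^{\otimes3}$ presents $\Mbar_{g,n}$ as a quotient of the kind in Corollary~\ref{cor:stack}. The universal curve is versal and is pointed by $p_1$, and $A\mapsto L_A$ is a group homomorphism. Apply the corollary with $X=J$ and with $X=\overline J$.
\end{proof}

The coordinates $(a_1,\dots,a_{n-1},k)$ identify $\Lambda$ with $\Z^n$, so \eqref{eq:newton} gives the expansion in Theorem~\ref{inthm:main}.

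\begin{corollary}
\begin{enumerate}
\item Let $\pi\colon\overline J\to\Mbar_{g,n}$ be as above, and let $\gamma\in\CH^*(\overline J)$ have any codimension. Then the Abel--Jacobi pullback $\pi_*(\gamma\cdot[\overline{\sigma_A}])$ is polynomial in $A$ of degree at most $2g$.
\item Let $g,r\geq1$, let $\ell$ be a prime, and put $N=\ell^{\,r+\lfloor\log_\ell2g\rfloor}$. For all $A,A'\in\Lambda$, the class $\DR_g(A+NA')-\DR_g(A)$ is divisible by $\ell^r$ in $\CH^g(\Mbar_{g,n})$.
\end{enumerate}
\end{corollary}
\begin{proof}
The stack $\overline J$ is smooth, and $\pi$ is proper and representable. So $\pi_*(\gamma\cdot-)$ is a homomorphism of integral Chow groups, which proves (1). The difference in (2) equals $\sum_{i=1}^{2g}\binom Ni\Delta_{A'}^i\DR_g(A)$. Each $\binom Ni=\frac Ni\binom{N-1}{i-1}$ in this sum is divisible by $\ell^r$.
\end{proof}

Now let $T$ be any algebraic stack of finite type over $\Bbbk$, and let $C\to T$ be a pointed nodal family of genus $g$, not necessarily versal. For $L\in\Pic_0(C)$, the class $\DR(L)$ is defined by pullback from a versal family, as follows.

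We may assume that $T$ is connected. Call a line bundle \emph{positive} if on every fibre it is very ample and has no $H^1$. Choose $\Hcal$, of some degree $b$, such that $\Hcal$ and $\Hcal\otimes L$ are positive. Let $\Bcal_b$ be the stack of all such tuples $(C,p,\Hcal,L)$. It is smooth over the stack of pointed prestable curves, so its universal curve is versal. Choosing bases for the sections of $\Hcal$ and $\Hcal\otimes L$ embeds $C$ in a product of projective spaces. This presents $\Bcal_b$ as a quotient as in Corollary~\ref{cor:stack}, with $U$ locally closed in a Hilbert scheme of pointed curves. The Chow ring of a smooth quotient stack equals its operational Chow ring \cite{EG}. So we can pull back the class of Definition~\ref{def:AJ} along $T\to\Bcal_b$ to get
\[
\DR(L)\in\CH^g_{\mathrm{op}}(T).
\]
This does not depend on $\Hcal$, since the stack that records two choices is smooth over each of the stacks that record one.

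On the Picard space over $\Bcal_b$, the involution $M\mapsto L\otimes M^{-1}$ exchanges $\sigma_L$ and $e$. Hence $\DR(L)$ is also the pullback along $L$ of the closure of the zero section. Its image with rational coefficients is thus the universal double ramification cycle of \cite[Section~3.2]{BHPSS}.

\begin{theorem}
\label{thm:universal}
The map $\DR\colon\Pic_0(C)\to\CH^g_{\mathrm{op}}(T)$ is polynomial of degree at most $2g$.
\end{theorem}
\begin{proof}
Let $L_0,\dots,L_{2g+1}\in\Pic_0(C)$, and put $L_I=L_0\otimes\bigotimes_{i\in I}L_i$ for $I\subset\{1,\dots,2g+1\}$. Choose $\Hcal$, of degree $b$, such that $\Hcal$ and all $\Hcal\otimes L_I$ are positive. Let $\Bcal$ be the stack of all tuples $(C,p,\Hcal,L_0,\dots,L_{2g+1})$ with these properties. Its universal curve is versal. Embedding the curves by $\Hcal$ and the $\Hcal\otimes L_I$ with $|I|\leq1$ shows as above that Corollary~\ref{cor:stack} applies. Hence
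\[
\sum_I(-1)^{|I|}\DR(L_I)=0\qquad\text{in }\CH^g(\Bcal).
\]
Each $L_I$ defines a smooth morphism $\Bcal\to\Bcal_b$, so each term is pulled back from $\Bcal_b$. Pulling back the relation along $T\to\Bcal$ proves the theorem.
\end{proof}

We end with two remarks on the limits of Theorem~\ref{thm:main}, both over $\mathbb C$.

\begin{remark}
\label{rem:sharp}
For $n\geq2$ the degree of $\DR_g$ is exactly $2g$. Indeed, for $k=0$, \cite[Theorem~1]{BSSZ} states that the integral of $\psi_1^{2g-3+n}$ over $\DR_g(A)$ is the coefficient of $z^{2g}$ in $\mathcal S(z)^{-1}\prod_{i\geq2}\mathcal S(a_iz)$, where $\mathcal S(z)=\sinh(z/2)/(z/2)$.

The bound can also be attained on a torsion quotient, which rational coefficients do not see. Suppose that $\ell=2g+1$ is prime. The curve $y^2=x^\ell+1$, marked at $p_1=(0,1)$ and $p_2=\infty$, gives a map $B\mu_\ell\to\Mcal_{g,2}$, and $\CH^g(B\mu_\ell)=(\Z/\ell)\,t^g$. The class of $p_1-p_2$ has order $\ell$. So the pullback of $\DR_g(a,-a)$ is zero if $\ell\nmid a$. If $\ell\mid a$, it is the top Chern class $\pm g!\,t^g$ of the dual of the Hodge bundle. The pullback therefore equals
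\[
\pm g!\,(1-a^{2g})\,t^g,
\]
which has degree exactly $2g$.
\end{remark}

\begin{remark}
\label{rem:K}
The $K$-theoretic double ramification class of \cite{ACH} is not even quasi-polynomial. Take $g=1$ and $A=(a,-a)$ with $a>0$. The class is the pushforward of the structure sheaf of the divisor cut out by $e$ on the normalisation of $\overline{\sigma_A}$. Above the curve with two components meeting twice, this divisor has local equations $t_1^w/t_2^{a-w}=\text{(a unit from the base)}$, for $0<w<a$, so it is transverse to the exceptional divisors. Elsewhere it is \'etale over $\Mbar_{1,1}$. It is therefore smooth, with coarse space $\bigsqcup_{N\mid a}X_1(N)$. For $a$ prime to $6$, the genus formula for $X_1(N)$ \cite[Section~3.9]{DS} gives the Euler characteristic
\[
\frac34-\frac{a^2-1}{24}+\frac14\sum_{w=1}^a\gcd(w,a).
\]
The last sum is $2\ell-1$ when $a=\ell$ is prime, and $3\ell^2-2\ell$ when $a=\ell^2$. Taking primes $\ell\equiv1\pmod M$ shows that it is not polynomial on the positive integers $a\equiv 1\pmod M$, for any $M$.
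\end{remark}

\end{document}
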